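\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\fH}{{\mathfrak H}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Frob}{{\rm Frob}}
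\newcommand{\Nrd}{{\rm Nrd}}
\newcommand{\Trd}{{\rm Trd}}
\newcommand{\RC}{{\rm RC}}
\DeclareMathOperator{\tr}{tr}
\newcommand{\lra}{\longrightarrow}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Superrigidity of the $p$-adic Eichler--Shimura representation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents \pagebreak

\section{Introduction}
\label{sec:intro}

Throughout, $p$ is any prime and $N$ is a product of an odd number of distinct primes, all different from $p$. We regard $\Qbar$ as a subfield both of $\C$ and of $\Qbar_p$. Let $\cA$ be the set of normalized newforms of trivial character, of any even weight and of any level $Np^n$, $n\ge0$. We write the weight of $f\in\cA$ as $2m(f)+2$, and set
$$
\lambda_j(f):=j^{-m(f)}a_j(f),
$$
where $a_j(f)$ is the $j$-th Fourier coefficient. For a prime $q\mid N$ one has $\lambda_q(f)=\pm1$, so $\cA$ is the disjoint union of subsets $\cA_\eps$ indexed by the vectors of signs $\eps=(\eps_q)_{q\mid N}$. In this normalization, the theory of Eichler, Shimura and Deligne reads as follows.

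\begin{theorem}[\cite{deligne}]
\label{thm:deligne}
For every $f\in\cA$ there is a continuous semisimple representation $\rho_f\colon G_\Q\lra\GL_2(\Qbar_p)$, unramified at the primes $\ell\nmid Np$, such that $\rho_f(\Frob_\ell)$ has characteristic polynomial $X^2-\lambda_\ell(f)X+\ell$.
\end{theorem}

These representations vary $p$-adically. The functions $\lambda_j$ on $\cA$, for $p\nmid j$, span a ring $T$ over $\Z$. Its closure $\T$ in $\prod_{f\in\cA}\Qbar_p$ is the {\em big Hecke algebra}, and for every $g\in G_\Q$ the function $f\mapsto\tr\rho_f(g)$ belongs to $\T$. Andreatta, Iovita and Stevens \cite{AIS} explained the variation geometrically in finite slope. They found the representation in the \'etale cohomology of a modular curve with coefficients in a sheaf of distributions, and interpolated its Hodge--Tate decomposition.

The family $(\rho_f)$ thus has two properties of quite different natures: it is $p$-adic analytic, and its classical members are motivic. The same holds for anything made from it by linear algebra. In this article we ask whether there are other such families over $\T$, and we prove that there are none. The key is a description of the elements of $\T$ whose classical values look like traces of Frobenius.

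\begin{definition}
\label{def:arithmetic}
Let $C\ge1$ be an integer. An element $t\in\T[1/p]$ is {\em arithmetic, with denominator $C$,} if there is a real number $A\ge2$ such that for all $f\in\cA$:

i) $t(f)\in\Qbar$, and $t(f^\sigma)=\sigma\bigl(t(f)\bigr)$ for all $\sigma\in G_\Q$;

ii) $C^{m(f)+1}t(f)$ is an algebraic integer;

iii) the complex absolute value of $t(f)$ is at most $A^{m(f)+1}$.
\end{definition}

Every element of $T\otimes\Q$ is arithmetic. Our main result is the converse.

\begin{theorem}
\label{thm:mainintro}
The arithmetic elements of $\T[1/p]$ are exactly the finite $\Q$-linear combinations of Hecke operators. More precisely, an arithmetic element with denominator $C$ is a $\Q$-linear combination of the $\lambda_{ie}$ with $i\mid C$, $(i,Np)=1$ and $e\mid N$.
\end{theorem}

So the countable ring $T\otimes\Q$ is cut out of its $p$-adic completion by conditions on algebraicity and size. Note that nothing is assumed about congruences modulo primes other than $p$. For Galois representations we deduce the following.

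\begin{theorem}
\label{thm:galoisintro}
Let $R_f$, for $f\in\cA$, be continuous semisimple representations of $G_\Q$ on finite dimensional $\Qbar_p$-vector spaces, all unramified outside one finite set of primes $\Sigma$. Suppose that there is an integer $a\ge0$ such that, for every $\ell\notin\Sigma$, the function $f\mapsto\tr R_f(\Frob_\ell)$ is an arithmetic element of $\T[1/p]$ with denominator $\ell^a$. Then for each $\eps$ there are representations $W_0,\dots,W_a$ of $G_\Q$, independent of $f$, such that
$$
R_f\cong\bigoplus_{i=0}^aW_i\otimes\Sym^i\rho_f\qquad\mbox{for all }f\in\cA_\eps .
$$
\end{theorem}

The hypotheses are those which a family of motives would satisfy. The traces lie in $\T[1/p]$ as soon as the $R_f$ are the specializations of one representation, or pseudo-representation, over $\T$. Condition i) says that the $R_{f^\sigma}$ are the members above $p$ of one compatible system with coefficients in the Hecke field of $f$. Conditions ii) and iii) follow from the Weil conjectures if $R_f$ occurs in $H^\ast(X_{f,\Qbar},\Qbar_p(r_f))$, where $X_f$ is smooth and proper with good reduction outside $\Sigma$, and $\dim X_f$ and $|r_f|$ grow at most linearly with the weight.

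If the $R_f$ are attached to automorphic representations $\Pi_f$ of $\GL_d$, the conclusion says that $f\mapsto\Pi_f$ is, at almost all places, the transfer along a homomorphism of $L$-groups. Theorem \ref{thm:galoisintro} is therefore a converse to Langlands functoriality for $\PGL_2$: a transfer which is $p$-adic analytic, commutes with Galois conjugation and changes weights at most linearly has to be functorial. It is not assumed that $\Pi_{f,\ell}$ depends only on the local component of $f$ at $\ell$; this is part of the conclusion. The title refers to the analogy with Margulis' superrigidity theorem for local systems on locally symmetric spaces.

\bigskip
\noindent
The closest earlier results that we know of concern ordinary families. Hida \cite{hida} proved that a Hida family has complex multiplication if the Hecke eigenvalues of its members of a fixed weight generate a finite extension of $\Q(\mu_{p^\infty})$. His proof, like its extension by Stubley \cite{stubley}, rests on rigidity lemmas for power series in one variable which take special algebraic values at roots of unity. The model for statements of this kind is P\'olya's theorem on integer valued entire functions \cite{polya}. Galois conjugation has also been played against congruences in Dieulefait's method of weight reduction \cite{dieulefait}. In our situation there is no group law on the parameter space, and no condition on slopes or on degrees of Hecke fields.

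\bigskip
\noindent
The proof of theorem \ref{thm:mainintro} shows that an arithmetic element satisfies a trace formula, and then that the trace formula is rigid. There are three steps.

First, the geometric side of the trace formula, being a $p$-adic limit, makes sense for every $t\in\T$. It is a $p$-adic measure on the line of characteristic polynomials, and its moments are the traces of $t$ in the various weights. Raising the level at $p$ restricts the measure to a small disc. If $t$ is arithmetic, the moments on every such disc are rational numbers of exponential height, and the method of Borel and Dwork \cite{dwork} shows that the measure is a finite sum of Dirac masses. Hence the traces of $t\lambda_j$ are given by a formula of Eichler--Selberg shape, with unknown rational numbers of bounded denominator in place of the class numbers.

Second, we run backwards Zagier's proof of the Eichler--Selberg formula by Rankin--Cohen brackets (see \cite[\S7]{mertens}). The unknown numbers are the coefficients of a function $H(\tau_1,\tau_2)$ which is modular of weight $(1/2,3/2)$ for the diagonal action and periodic in each variable. It follows that $H$ is modular in each variable separately, at first only for a subgroup of infinite index. Its coefficients have bounded denominators, and the theorem of Calegari, Dimitrov and Tang \cite{CDT} lets us pass to a congruence subgroup.

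Third, the theorem of Serre and Stark \cite{SS} determines the Eisenstein part of $H$, which turns out to be that of a Hecke operator $P$. The cuspidal part contributes little, so that $t-P$ tends to $0$ in mean square. Positivity in the trace formula for $(t-P)^2$ then gives $t=P$.

Our hypothesis on $N$ is a real limitation of the argument. It allows us to work with a maximal order in a definite quaternion algebra. For $N=1$ the trace formula has hyperbolic terms and $H$ is only mock modular; we do not treat that case, nor general tame levels.

\bigskip
\noindent
{\bf Notations.} The letters $\ell$ and $q$ denote primes, and $q$ always divides $N$. We write $\fH$ for the upper half plane and $\mathbf e(z):=e^{2\pi iz}$. An absolute value without subscript is the complex one. A measure on a compact subset $\Omega\subset\Q_p$ is a bounded linear form on the continuous functions $\Omega\lra\Q_p$. We denote by $e_\eps:=\prod_{q\mid N}(1+\eps_q\lambda_q)/2$ the characteristic function of $\cA_\eps$.

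\section{Traces in $p$-adic families}
\label{sec:traces}

\subsection{The set-up}
\label{sec:setup}

Let $D$ be the definite quaternion algebra over $\Q$ of discriminant $N$, let $O\subset D$ be a maximal order, and let $G$ be the algebraic group $D^\times$ modulo its centre. Let $K_\ell\subset G(\Q_\ell)$ be the image of $O_\ell^\times$, which we give volume $1$. Put $K:=\prod_\ell K_\ell$ and $K^p:=\prod_{\ell\ne p}K_\ell$. We identify $K_p$ with $\PGL_2(\Z_p)$. For $n\ge1$ its principal congruence subgroup $K(p^n)$ has index $p^{3n-2}(p^2-1)$. Let $x_1,\dots,x_h$ represent $G(\Q)\backslash G(\A_f)/K$, and let $\Gamma_i$ be the finite group $G(\Q)\cap x_iKx_i^{-1}$.

The function
$$
s(\gamma):=\Trd(\gamma)^2/\Nrd(\gamma)
$$
is a class function on $G$. On $G(\Q)$ it takes values in $[0,4]$, and the value $4$ only at the identity. Let $V_m$ be the irreducible representation of $G$ of dimension $2m+1$. It is defined over $\Q$, and its character is $P_m(s(\gamma))$, where $P_m\in\Z[s]$ is the monic polynomial of degree $m$ defined by
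$$
P_m(x+2+x^{-1})=x^m+x^{m-1}+\dots+x^{-m}.
$$
We have $P_m(4)=2m+1$ and
\begin{equation}
\label{eq:P}
P_{m+2}+P_m=(s-2)P_{m+1},\qquad P_m(2+2\cos\theta)=\frac{\sin\bigl((m+\frac12)\theta\bigr)}{\sin(\theta/2)}.
\end{equation}
The sequences $\bigl(P_m(s)\bigr)_{m\ge0}$ attached to distinct numbers $s$ are linearly independent.

Let $\cM_m$ be the space of smooth functions $F\colon G(\A_f)/K^p\lra V_m$ with $F(\gamma x)=\gamma F(x)$ for $\gamma\in G(\Q)$. It is a $\Q$-vector space, and
\begin{equation}
\label{eq:dim}
\dim\cM_m^{K(p^n)}\le(2m+1)\,h\,[K_p:K(p^n)].
\end{equation}
Let $\phi_{j,\ell}$ be the characteristic function of the image in $G(\Q_\ell)$ of the set of $g\in O_\ell$ with $v_\ell(\Nrd\,g)=v_\ell(j)$. Put $\phi_j:=\otimes_\ell\phi_{j,\ell}$ and $\phi_j^p:=\otimes_{\ell\ne p}\phi_{j,\ell}$.

We enlarge $\cA$ to a set $\cA^+$ by adding the finitely many characters $\chi\circ\Nrd$, where $\chi$ is a Dirichlet character of $p$-power conductor with $\chi^2=1$. For these we put $m(\chi):=0$ and $\lambda_j(\chi):=\chi(j)\sigma_N(j)$, where $\sigma_N(j)$ is the sum of the divisors of $j$ prime to $N$. The Jacquet--Langlands correspondence \cite{JL} gives
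\begin{equation}
\label{eq:JL}
\cM_m\otimes\Qbar\cong\bigoplus_{f\in\cA^+,\ m(f)=m}\pi_f,
\end{equation}
where $\pi_f$ is the local component of $f$ at $p$, and $\phi_j^p$ acts on $\pi_f$ by $\lambda_j(f)$ when $p\nmid j$.

Let $\cA_0^+$ be the set of $f\in\cA^+$ with $\pi_f$ unramified. It consists of the newforms of level $N$ and the trivial character $\one$. On $\cA_0^+$ the operator $\phi_j$ has eigenvalue $\lambda_j$ for all $j\ge1$, and
\begin{equation}
\label{eq:hecke}
\lambda_i\lambda_j=\sum_{d\mid(i,j),\ (d,N)=1}d\,\lambda_{ij/d^2},\qquad|\lambda_j|\le\sigma_N(j)\le j^2.
\end{equation}
The same holds on $\cA^+$ for indices prime to $p$.

We define $T^+$ and $\T^+$ as we did $T$ and $\T$, with $\cA^+$ in place of $\cA$. The ring $\T^+$ is compact and metrizable, so the restriction $\T^+\lra\T$ is surjective. We call an element of $\T^+[1/p]$ arithmetic if its restriction to $\cA$ is. Its values at the characters $\chi$ lie in $\Q_p$, and we assume nothing about them.

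\subsection{The trace formula as a measure}
\label{sec:measure}

By a {\em test function} we mean a locally constant, compactly supported function $\phi\colon G(\Q_p)\lra\Z$ which is invariant under conjugation by $K_p$. If $B\subset\Q_p$ is compact and open, the product $\phi_B$ of $\phi$ with the characteristic function of $s^{-1}(B)$ is again a test function. For $t\in\T^+[1/p]$ we consider the finite sum
$$
z_m(t,\phi):=\sum_{f\in\cA^+,\ m(f)=m}t(f)\tr\pi_f(\phi).
$$
Integrating the kernel of $\phi^p_j\otimes\phi$ on $\cM_m$ over the diagonal gives, for $p\nmid j$,
\begin{equation}
\label{eq:TF}
z_m(\lambda_j,\phi)=\sum_{i=1}^h\frac1{|\Gamma_i|}\sum_{\gamma\in G(\Q)}(\phi_j^p\otimes\phi)(x_i^{-1}\gamma x_i)\,P_m\bigl(s(\gamma)\bigr).
\end{equation}
Put $w:=\prod_i|\Gamma_i|$.

\begin{lemma}
\label{lemma:measure}
Let $t\in p^{-e}\T^+$ and let $\phi$ be a test function. There is a measure $\mu=\mu_{t,\phi}$ on the compact set $s({\rm supp}\,\phi)\subset\Q_p$ such that
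$$
z_m(t,\phi_B)=\int_BP_m(s)\,d\mu(s)
$$
for all $m\ge0$ and all compact open $B\subset\Q_p$. Moreover $\mu(B)\in p^{-e}w^{-1}\Z_p$.
\end{lemma}

\begin{proof}
We may take $e=0$. For $t\in T^+$, formula (\ref{eq:TF}) provides a finite sum of Dirac masses with coefficients in $w^{-1}\Z$. In general $t$ is the limit of a sequence $t_\nu\in T^+$. The measures with values in $w^{-1}\Z_p$ form a compact metrizable set for the weak topology, so a subsequence of the $\mu_{t_\nu,\phi}$ converges. As $z_m(\cdot,\phi_B)$ is a finite sum, the identity passes to the limit.
\end{proof}

\subsection{Density of the forms of level $N$}

The next lemma is a standard instance of Emerton's method of capture; see \cite{EP}.

\begin{lemma}
\label{lemma:density}
An element $t\in\T^+[1/p]$ which vanishes on $\cA_0^+$ is zero.
\end{lemma}

\begin{proof}
We may assume that $t$ is the limit of a sequence $t_\nu$ of $\Z$-linear combinations of the operators $\phi_j^p$. These act with norm at most $1$ on the Banach space
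$$
\mathcal S:=\mathcal C\bigl(G(\Q)\backslash G(\A_f)/K^p,\Q_p\bigr)\cong\bigoplus_i\mathcal C(\Gamma_i\backslash K_p,\Q_p).
$$
After extension of scalars, the locally algebraic vectors of $\mathcal S$ are the sum of the $\pi_f\otimes V_{m(f)}$ for $f\in\cA^+$. The vectors which are algebraic under all of $K_p$ involve only the $f\in\cA_0^+$. They are dense, because the regular functions on the affine variety $\PGL_2$ are dense in $\mathcal C(K_p,\Q_p)$ and can be averaged over $\Gamma_i$. So $t_\nu v\to0$ for $v$ in a dense subspace, and hence for every $v\in\mathcal S$. Taking for $v$ an eigenvector attached to $f$, over a finite extension of $\Q_p$, we get $t(f)=0$.
\end{proof}

\section{The trace formula for an arithmetic element}
\label{sec:arithmetic}

In this section $t\in\T^+[1/p]$ is arithmetic, with constants $C$ and $A$ as in definition \ref{def:arithmetic}. For $f\in\cA$, condition i) shows that $t(f)$ lies in the Hecke field of $f$. In particular it is real.

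\subsection{The measure has finite support}
\label{sec:finite}

\begin{lemma}
\label{lemma:rational}
Let $\phi$ be a test function. For $m\ge1$ the number $z_m(t,\phi)$ is rational, and
$$
(p^2-1)\,C^{m+1}z_m(t,\phi)\in\Z[1/p],\qquad|z_m(t,\phi)|\ll_\phi(m+1)\sup_{m(f)=m}|t(f)|.
$$
For $m=0$ the first assertion holds for the part of the sum over $f\in\cA$.
\end{lemma}

\begin{proof}
Since $\cM_m$ is defined over $\Q$, we have $\tr\pi_{f^\sigma}(\phi)=\sigma\bigl(\tr\pi_f(\phi)\bigr)$. Together with condition i) this gives the rationality.

Choose $n\ge1$ such that $\phi$ is bi-invariant under $K(p^n)$. For $\ell\ne p$, a $K_\ell$-stable lattice $\Lambda\subset V_m\otimes\Q_\ell$ defines the lattice of those $F\in\cM_m\otimes\Q_\ell$ with $x_\ell^{-1}F(x)\in\Lambda$ for all $x$. This lattice is stable under $G(\Q_p)$. Hence the eigenvalues of $[K_p:K(p^n)]\phi$ are integral away from $p$, and the assertion on denominators follows from condition ii).

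Finally, $\pi_f$ is unitary, so $|\tr\pi_f(\phi)|\le\|\phi\|_1\dim\pi_f^{K(p^n)}$. We conclude by (\ref{eq:dim}).
\end{proof}

\begin{proposition}
\label{prop:finite}
For every test function $\phi$, the measure $\mu_{t,\phi}$ is a finite sum $\sum_sc(s)\delta_s$ with $c(s)\in\Q$. Every point $s$ of its support is rational and satisfies
$$
Cs\in\Z[1/p],\qquad|s-2|\le A+1.
$$
If $t$ is bounded on $\cA$, then $s\in[0,4]$.
\end{proposition}

\begin{proof}
Write $\mu=\mu_{t,\phi}$, and choose $R\ge1$ such that $|s|_p\le R$ on $s({\rm supp}\,\phi)$. Choose $\delta>0$ with
\begin{equation}
\label{eq:delta}
\delta R\,(AC)^2<1.
\end{equation}
Finitely many discs of radius $\delta$ cover $s({\rm supp}\,\phi)$. Let $B$ be one of them, with centre $b$, and put $z_m:=z_m(t,\phi_B)$.

For a measure $\nu$ on $B\cap s({\rm supp}\,\phi)$, let $\Lambda_\nu$ be the linear form on $\Q_p[X]$ given by $\Lambda_\nu(X^m)=\int P_m\,d\nu$. Put $Y:=X^2-(b-2)X+1$. The recurrence (\ref{eq:P}) gives $\Lambda_\nu(X^mY^i)=\int(s-b)^iP_{m+i}\,d\nu$, and therefore
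\begin{equation}
\label{eq:small}
|\Lambda_\nu(X^mY^i)|_p\ll_\nu R^m(\delta R)^i.
\end{equation}
We write $\Lambda$ for the form attached to $\mu|_B$, so that $\Lambda(X^m)=z_m$.

\medskip
\noindent
{\it Claim 1.} The sequence $(z_m)_{m\ge1}$ eventually satisfies a linear recurrence over $\Q$.

\medskip
Consider the rational number $H_n:=\det(z_{1+i+i'})_{0\le i,i'<n}$. It is the discriminant of the bilinear form $(Q,Q')\mapsto\Lambda(XQQ')$ in the basis $(X^i)_{i<n}$. We may replace $X^i$ by the monic polynomial $X^{i-2\lfloor i/2\rfloor}Y^{\lfloor i/2\rfloor}$ of the same degree. Then (\ref{eq:small}) gives
$$
|H_n|_p\le e^{O(n)}(\delta R)^{n^2/2}.
$$
In each term of the original determinant the indices add up to $n^2$. So lemma \ref{lemma:rational} gives
$$
|H_n|\prod_{\ell\ne p}|H_n|_\ell\le e^{O(n\log n)}(AC)^{n^2}.
$$
By (\ref{eq:delta}) and the product formula, $H_n=0$ for all large $n$. Claim 1 follows by Kronecker's criterion.

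\medskip
\noindent
{\it Claim 2.} The measure $\mu|_B$ has finite support.

\medskip
By Claim 1 there is $Q\in\Q[X]$, with $Q(0)\ne0$, such that $\Lambda(X^mQ)=0$ for all large $m$. Multiplying $Q$ by its reciprocal polynomial, we may assume that $Q=X^dE(X+2+X^{-1})$ for a non-zero polynomial $E$ of degree $d$. Put $\nu:=E(s)\mu|_B$. By (\ref{eq:P}) we have $\Lambda(X^mQ)=\Lambda_\nu(X^{m+d})$. So $\Lambda_\nu(X^m)=0$ for all large $m$.

Suppose that $\Lambda_\nu\ne0$, and let $m$ be the largest index with $\Lambda_\nu(X^m)\ne0$. As $Y(0)=1$, we have $\Lambda_\nu(X^mY^i)=\Lambda_\nu(X^m)$ for all $i$. This contradicts (\ref{eq:small}). Hence $\nu$ kills all polynomials, and $\nu=0$ by Mahler's theorem. Thus $\mu|_B$ is supported on the zeros of $E$, which proves Claim 2.

\medskip
Now let $s$ be a point of the support of $\mu$, with mass $c\ne0$. Shrink $B$ until it contains no other such point. Then $z_m=cP_m(s)$, and this is rational for $m\ge1$. No two consecutive $P_m(s)$ vanish, so the relation $z_{m+2}+z_m=(s-2)z_{m+1}$ shows that $s\in\Q$. It follows that $c\in\Q$.

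If $\ell\ne p$ and $|s|_\ell>1$, then $|P_m(s)|_\ell=|s|_\ell^m$, and lemma \ref{lemma:rational} forces $|Cs|_\ell\le1$. If $s\notin[0,4]$, write $s=x+2+x^{-1}$ with $x$ real and $|x|>1$. Then $|P_m(s)|\gg|x|^m$ for large $m$. By lemma \ref{lemma:rational} this forces $|x|\le A$, and it is impossible if $t$ is bounded.
\end{proof}

\subsection{Arithmetic elements are bounded}

\begin{proposition}
\label{prop:bounded}
We have $|t(f)|\le A^5C^3$ for all $f\in\cA$.
\end{proposition}

\begin{proof}
For $r\ge1$ the element $t^{2r}$ is arithmetic, with constants $C^{2r}$ and $A^{2r}$. Let $n$ be the least integer with $p^n>4(AC)^{2r}$, and let $\phi$ be the characteristic function of $K(p^n)$.

A point $s$ in the support of $\mu_{t^{2r},\phi}$ lies in $4+p^n\Z_p$. By proposition \ref{prop:finite}, $C^{2r}(s-4)$ is then an integer divisible by $p^n$, of absolute value at most $4(AC)^{2r}$. So $s=4$. Using (\ref{eq:dim}) we obtain
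$$
z_m(t^{2r},\phi)=\frac{2m+1}3\,z_1(t^{2r},\phi)\le(2m+1)\,h\,A^{4r}.
$$
For $m\ge1$ all the terms of $z_m(t^{2r},\phi)$ are non-negative. Fix $f$ with $m(f)=m\ge1$. For large $r$ we have $\pi_f^{K(p^n)}\ne0$, hence $\tr\pi_f(\phi)\ge p^{-3n}$. As $p^n\le4p(AC)^{2r}$, it follows that
$$
t(f)^{2r}\le(4p)^3(2m+1)\,h\,(A^5C^3)^{2r}.
$$
Now let $r\to\infty$. For $m(f)=0$ the bound follows from condition iii).
\end{proof}

\subsection{Geometric functions}
\label{sec:geometric}

We isolate what the above gives in level $N$. The prime $p$ plays no role in the following definition.

\begin{definition}
\label{def:geometric}
A function $u\colon\cA_0^+\lra\R$ is {\em geometric} if it is bounded, $u(\one)\in\Q$, and there are an integer $M\ge1$ and numbers $c_j(s)\in M^{-1}\Z$ such that, for all $j\ge1$ and $m\ge0$,
\begin{equation}
\label{eq:geometric}
\sum_{f\in\cA_0^+,\ m(f)=m}u(f)\lambda_j(f)=\sum_{s\in[0,4]\cap(Mj)^{-1}\Z}c_j(s)P_m(s).
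\end{equation}
We call the $c_j(s)$ the {\em masses} of $u$. They are determined by $u$.
\end{definition}

The constant function $1$ is geometric by (\ref{eq:TF}); in that case (\ref{eq:geometric}) is Eichler's trace formula. By (\ref{eq:hecke}), the geometric functions form a $\Q$-vector space which is stable under multiplication by every $\lambda_i$.

\begin{corollary}
\label{cor:geometric}
The restriction of $t$ to $\cA_0^+$ is geometric. If $c_j(s)\ne0$, then $Cjs\in\Z$ and $js\in\Z_p$.
\end{corollary}

\begin{proof}
Write $j=p^rj'$ with $p\nmid j'$. The left hand side of (\ref{eq:geometric}) is $z_m(t\lambda_{j'},\phi_{j,p})$. The element $t\lambda_{j'}$ is arithmetic with denominator $Cj'$, and it is bounded by proposition \ref{prop:bounded}. On the support of $\phi_{j,p}$ we have $p^rs\in\Z_p$. So proposition \ref{prop:finite} gives (\ref{eq:geometric}), with rational masses and with the stated support. The case $j=1$, $m=0$ shows that $t(\one)\in\Q$.

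It remains to bound the denominators of the masses independently of $j$. At $p$ this is the last assertion of lemma \ref{lemma:measure}. For the other primes, note that $c_j(s)=z_0\bigl(t\lambda_{j'},(\phi_{j,p})_B\bigr)$ for a small disc $B$ around $s$. In weight $2$ the numbers $\lambda_{j'}(f)$ are algebraic integers. So the proof of lemma \ref{lemma:rational} shows that $(p^2-1)c_j(s)$ lies in the $\Z[1/p]$-submodule of $\Q_p$ generated by $C^{-1}$ and the finitely many $t(\chi)$. This module does not depend on $j$, and its intersection with $\Q$ is finitely generated over $\Z[1/p]$.
\end{proof}

\section{Modular forms in two variables}
\label{sec:two}

In this section $u$ is a geometric function with $u=e_\eps u$ for some $\eps$. We keep the notation $M$ and $c_j(s)$ of definition \ref{def:geometric}.

\subsection{The generating series}

\begin{lemma}
\label{lemma:growth}
We have $c_j(s)\ll j^4$.
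\end{lemma}

\begin{proof}
The left hand side of (\ref{eq:geometric}) is $O\bigl((m+1)j^2\bigr)$. Dividing by $2m+1$ and letting $m\to\infty$ gives $c_j(4)\ll j^2$. Hence $\sum_{s<4}c_j(s)P_m(s)\ll(m+1)j^2$.

By (\ref{eq:P}) this sum is a linear combination of the exponentials $e^{\pm im\theta}$, where $s=2+2\cos\theta$ and $0<\theta\le\pi$. The coefficient of $e^{im\theta}$ has absolute value at least $|c_j(s)|/2$. There are $O(j)$ distinct frequencies modulo $2\pi$, at mutual distances $\gg1/j$. So the Gram matrix of these exponentials on the range $1\le m\le X$ has diagonal entries $X$ and all other entries $O(j)$. If $X$ is a large enough multiple of $j^2$, its least eigenvalue is at least $X/2$. This gives $c_j(s)\ll Xj^2$.
\end{proof}

To the trivial character we attach the Eisenstein series of weight $2$ and level $N$,
$$
E(\tau):=\frac1{24}\prod_{q\mid N}(q-1)+\sum_{j\ge1}\sigma_N(j)\,\mathbf e(j\tau).
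$$
With this convention we put
$$
F_m:=\sum_{f\in\cA_0^+,\ m(f)=m}u(f)f.
$$
The $j$-th Fourier coefficient of $F_m$ is $j^m\sum_sc_j(s)P_m(s)$. Let $c_0\in\Q$ be the constant term of $F_0$.

Let $\Gamma^+\subset\SL_2(\R)$ be the group generated by $\Gamma_0(N)$ and the Atkin--Lehner matrices $W_q$. As $N$ is squarefree, $\Gamma^+$ acts transitively on $\mathbb P^1(\Q)$. We have $F_m|_{2m+2}\gamma=\eps(\gamma)F_m$ for $\gamma\in\Gamma^+$, where $\eps(\cdot)$ is the character of $\Gamma^+/\Gamma_0(N)$ sending $W_q$ to $-\eps_q$. This character does not depend on $m$.

We define
\begin{equation}
\label{eq:H}
H(\tau_1,\tau_2):=c_0+\sum_{j\ge1}\sum_sc_j(s)\,\mathbf e(a\tau_1+b\tau_2),\qquad a:=\frac{js}4,\quad b:=j-a.
\end{equation}
Here $a$ and $b$ are non-negative elements of $(4M)^{-1}\Z$. By lemma \ref{lemma:growth}, $H$ is holomorphic on $\fH\times\fH$.

Two copies of the metaplectic double cover of $\SL_2(\R)$ act on functions on $\fH\times\fH$, with weight $1/2$ in $\tau_1$ and weight $3/2$ in $\tau_2$. We write $\tilde\gamma$ for a lift of $\gamma$, and $n(x)$ for the element which acts by the translation $\tau\mapsto\tau+x$.

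\begin{proposition}
\label{prop:diagonal}
For $\gamma\in\Gamma^+$ we have $H|(\tilde\gamma,\tilde\gamma)=\eps(\gamma)H$.
\end{proposition}

\begin{proof}
Let $D_i:=(2\pi\sqrt{-1})^{-1}\partial/\partial\tau_i$. Consider the Rankin--Cohen operators
$$
\RC_m(H):=\sum_{i=0}^m(-1)^i\binom{m-1/2}{m-i}\binom{m+1/2}{i}D_1^iD_2^{m-i}H\Big|_{\tau_1=\tau_2}.
$$
They satisfy $\RC_m\bigl(H|(\tilde\gamma,\tilde\gamma)\bigr)=\RC_m(H)|_{2m+2}\gamma$ for all $\gamma\in\SL_2(\R)$. This is \cite[Theorem 7.1]{cohen} for products of functions of one variable, and hence it is an identity of differential operators.

A holomorphic function killed by all the $\RC_m$ is zero. Indeed, if it vanishes to order exactly $m$ along the diagonal, then $\RC_m$ returns a non-zero multiple of its leading coefficient.

The value of $\RC_m$ on $\mathbf e(a\tau_1+b\tau_2)$ is $j^mP_m^{(-1/2,1/2)}(1-s/2)\,\mathbf e(j\tau)$, by the usual explicit formula for the Jacobi polynomials $P_m^{(\alpha,\beta)}$. By (\ref{eq:P}) we have $P_m^{(-1/2,1/2)}(1-s/2)=\kappa_mP_m(s)$ for a constant $\kappa_m\ne0$. Therefore $\RC_m(H)=\kappa_mF_m$ for all $m\ge0$. So $H|(\tilde\gamma,\tilde\gamma)-\eps(\gamma)H$ is killed by every $\RC_m$.
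\end{proof}

Put $L:=24MN$. Let $\widetilde\Delta$ be the normal closure of $n(L)$ in the metaplectic cover of $\SL_2(\Z)$, and let $\Delta\subset\Gamma(L)$ be its image.

\begin{corollary}
\label{cor:separate}
The function $H$ is invariant under $\widetilde\Delta\times\widetilde\Delta$.
\end{corollary}

\begin{proof}
By (\ref{eq:H}), $H$ is fixed by $\bigl(1,n(4M)\bigr)$. By proposition \ref{prop:diagonal} it is then fixed by $\bigl(1,\tilde\gamma n(4M)\tilde\gamma^{-1}\bigr)$ for all $\gamma\in\Gamma^+$.

Given $\sigma\in\SL_2(\Z)$, choose $\gamma\in\Gamma^+$ with $\gamma\infty=\sigma\infty$. Since $\Gamma^+$ normalizes $\Gamma_0(N)$, we have $\tilde\gamma n(x)\tilde\gamma^{-1}=\tilde\sigma n(dx)\tilde\sigma^{-1}$ for all $x\in\R$, where $d\mid N$ is the width of the cusp $\sigma\infty$ for $\Gamma_0(N)$. As $4Md$ divides $L$, the function $H$ is fixed by $\bigl(1,\tilde\sigma n(L)\tilde\sigma^{-1}\bigr)$. The same argument applies to the first variable.
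\end{proof}

\subsection{The congruence property}

The group $\Delta$ has infinite index in $\SL_2(\Z)$. To go further we need the integrality of the masses, and the following theorem.

\begin{theorem}[{\cite[Theorem 1.0.1]{CDT}}]
\label{thm:CDT}
Let $F$ be holomorphic on $\fH$, modular of integral weight for a subgroup of finite index in $\SL_2(\Z)$, and meromorphic at the cusps. If $F\in\Z[\![\mathbf e(\tau/L)]\!]$, then $F$ is modular for a congruence subgroup.
\end{theorem}

Let $\eta$ be Dedekind's function. It is fixed by $\widetilde\Delta$, because $24\mid L$. For $r\in\{1,3\}$ let $\mathsf M_{r/2}$ be the space of holomorphic functions $g$ on $\fH$ such that $g/\eta^r$ is invariant under $\Gamma(L)$ and $g$ is holomorphic at the cusps in weight $r/2$. This space has finite dimension.

\begin{lemma}
\label{lemma:congruence}
Let $g=\sum_{n\ge0}g_n\mathbf e(n\tau/L)$, where the $g_n$ are rational numbers of bounded denominator and polynomial growth. If $g$ is invariant under $\widetilde\Delta$ in weight $r/2$, then $g\in\mathsf M_{r/2}$.
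\end{lemma}

\begin{proof}
For $\sigma\in\SL_2(\Z)$ the function $g|\tilde\sigma$ has period $L$. It grows at most polynomially at $i\infty$, by the hypothesis on the $g_n$, so it is bounded there. Hence $\Phi:=g/\eta^r$ is a meromorphic function on the Riemann surface
$$
X:=\Delta\backslash\bigl(\fH\cup\mathbb P^1(\Q)\bigr).
$$
So is the modular invariant $J$. The function $x:=\mathbf e(\tau/L)$ is a local parameter at the cusp $\infty$. After scaling $g$, both $\Phi$ and $J$ lie in $\Z(\!(x)\!)$.

We show that $\Phi$ is algebraic over $\Q(J)$. This is a case of Andr\'e's criterion \cite{andre}, applied as in \cite[\S1.1]{CDT}, and we give the short argument.

The surface $X$ maps onto the compact modular curve $X(L)$, of genus at least $2$. So its universal cover is the unit disc. The natural map from the disc $|x|<1$ to $X$ lifts to a self-map of the disc fixing $0$. It misses the cusp $0$, so the lift is not an automorphism. By Schwarz's lemma its local inverse $x=\psi(z)$ satisfies $|\psi'(0)|>1$. As functions of $z$, both $\Phi$ and $J$ extend meromorphically to $|z|<1$. Choose $\varrho<1$ with $\varrho|\psi'(0)|>1$. Choose a polynomial $\beta$ with $\beta(0)=1$, and an integer $e\ge0$, such that $z^e\beta\Phi$ and $z^e\beta J$ are holomorphic on $|z|\le\varrho$.

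Suppose that the $n=d^2$ series $\Phi^iJ^{i'}$, for $0\le i,i'<d$, are linearly independent. Let $v_1<\dots<v_n$ be the orders at $x=0$ of the non-zero elements of their span. Then $v_\nu\ge\nu-1-2ed$. The determinant formed from the coefficients of $x^{v_1},\dots,x^{v_n}$ in these $n$ series is a non-zero integer. Now form the determinant of the coefficients of $z^{v_1},\dots,z^{v_n}$ in the $\beta^{2d}\Phi^iJ^{i'}$. A basis in echelon form shows that it equals the first determinant times $\prod_\nu\psi'(0)^{v_\nu}$. Cauchy's inequalities therefore give
$$
\bigl(\varrho|\psi'(0)|\bigr)^{v_1+\dots+v_n}\le n!\,e^{O(dn)}.
$$
As $\sum v_\nu\ge d^4/2-O(d^3)$, this is false for large $d$. So $\Phi$ is algebraic over $\Q(J)$.

The translates of $\Phi$ under $\SL_2(\Z)$ are roots of one polynomial over $\Q(J)$. Hence the stabilizer of $\Phi$ has finite index. By theorem \ref{thm:CDT}, applied to $\eta^{24}\Phi$, it is a congruence subgroup. It contains $\pm\Delta$, so it contains $\Gamma(L)$ by Wohlfahrt's theorem \cite{wohlfahrt}.
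\end{proof}

\begin{corollary}
\label{cor:tensor}
We have $H\in\mathsf M_{1/2}\otimes\mathsf M_{3/2}$.
\end{corollary}

\begin{proof}
Write $H=\sum_a\mathbf e(a\tau_1)h_a(\tau_2)=\sum_bg_b(\tau_1)\mathbf e(b\tau_2)$. By corollary \ref{cor:separate} and lemmas \ref{lemma:growth} and \ref{lemma:congruence}, each $h_a$ lies in $\mathsf M_{3/2}$ and each $g_b$ lies in $\mathsf M_{1/2}$. Choose a basis $(h^{(i)})$ of $\mathsf M_{3/2}$ dual to finitely many Fourier coefficients, of exponents $b_i$. Then $H=\sum_ig_{b_i}\otimes h^{(i)}$.
\end{proof}

Serre and Stark \cite{SS} proved that every holomorphic modular form of weight $1/2$ on a group $\Gamma_1(4n)$ is a linear combination of series $\sum_{r\in\Z}\psi(r)\mathbf e(cr^2\tau)$, with $\psi$ a Dirichlet character and $c\ge1$ an integer. This applies to $g(L\tau)$ for $g\in\mathsf M_{1/2}$. We shall use two consequences.

\medskip
(SS1) If $g=\sum_ag(a)\mathbf e(a\tau)\in\mathsf M_{1/2}$, then $\sum_{a\le X}|g(a)|\ll X^{1/2}$ for $X\ge1$.

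\medskip
(SS2) There is a multiple $L_1$ of $N$ with the following property. For $d$ squarefree and $r\ge1$, the mass $c_{dr^2}(4)$ is zero unless $d\mid L_1$, and it depends only on $d$ and on $r$ modulo $L_1$.

\medskip
\noindent
The second one comes from the form $g_0=c_0+\sum_jc_j(4)\mathbf e(j\tau)\in\mathsf M_{1/2}$.

\section{Rigidity of the trace formula}
\label{sec:rigidity}

The goal of this section is the following statement about modular forms of level $N$.

\begin{theorem}
\label{thm:rigidity}
If $u$ and $u^2$ are both geometric, then $u$ is a $\Q$-linear combination of the functions $\lambda_j$, $j\ge1$, on $\cA_0^+$.
\end{theorem}

We may treat each $e_\eps u$ separately, so we continue to assume that $u=e_\eps u$.

\subsection{The identity term}
\label{sec:identity}

By a {\em Hecke polynomial} we mean a real polynomial in the $\lambda_\ell$ with $\ell\nmid N$. For such a polynomial $P$ put
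$$
I_u(P):=\lim_{m\to\infty}\frac1{2m+1}\sum_{f\in\cA_0^+,\ m(f)=m}u(f)P(f).
$$
By (\ref{eq:geometric}) the limit exists, and $I_u(\lambda_j)=c_j(4)$. We write $I:=I_{e_\eps}$. Now $\phi_j(1)$ is $1$ if $j$ is a square and $0$ otherwise. So (\ref{eq:TF}) shows that there is a rational number $\kappa>0$ such that, for $(j,N)=1$,
\begin{equation}
\label{eq:plancherel}
I(\lambda_j)=\kappa\ \mbox{ if $j$ is a square},\qquad I(\lambda_j)=0\ \mbox{ otherwise}.
\end{equation}

To express such functionals as integrals, write $\lambda_\ell=2\sqrt\ell\cos\theta$. Then $\lambda_{\ell^v}=\ell^{v/2}U_v(\theta)$, where the functions $U_v(\theta)=\sin((v+1)\theta)/\sin\theta$ are orthonormal for the measure $\frac2\pi\sin^2\theta\,d\theta$ on $[0,\pi]$. For $|y|=1$ put
$$
k_{\ell,y}(\theta):=\sum_{r\ge0}(y/\ell)^rU_{2r}(\theta)=\frac{1+y/\ell}{(1-ye^{2i\theta}/\ell)(1-ye^{-2i\theta}/\ell)},
$$
and let $d\nu_{\ell,y}:=k_{\ell,y}(\theta)\frac2\pi\sin^2\theta\,d\theta$. The integral of $\lambda_{\ell^v}$ against $\nu_{\ell,y}$ is $y^{v/2}$ for even $v$ and $0$ for odd $v$. The positive measure $\nu_{\ell,1}$ is the Plancherel measure, as in \cite{serre}. By (\ref{eq:plancherel}), $I$ is integration against $\kappa\prod_\ell\nu_{\ell,1}$.

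\begin{proposition}
\label{prop:identity}
There is a Hecke polynomial $P$ with rational coefficients such that the masses at $s=4$ of the geometric function $u-e_\eps P$ all vanish.
\end{proposition}

\begin{proof}
Let $L_1$ be as in (SS2).

\medskip
\noindent
{\it Claim.} Let $i$ be prime to $N$, with all its prime factors dividing $L_1$. Then $c_{ir^2}(4)$ is independent of $r$, for $r$ prime to $L_1$.

\medskip
By (SS2) we can write $c_{ir^2}(4)=\sum_\xi w_\xi\xi(r)$, where $\xi$ runs over the characters of $(\Z/L_1\Z)^\times$. Let $\cP$ be a finite set of primes not dividing $L_1$, and let $Q=\prod_{\ell\in\cP}Q_\ell(\lambda_\ell)^2$ with real polynomials $Q_\ell$. The function $u\lambda_i$ is bounded and $Q$ is non-negative. Hence $|I_u(\lambda_iQ)|\ll I(Q)$, that is,
$$
\Bigl|\sum_\xi w_\xi\prod_{\ell\in\cP}\int Q_\ell^2\,d\nu_{\ell,\xi(\ell)}\Bigr|\ll\prod_{\ell\in\cP}\int Q_\ell^2\,d\nu_{\ell,1}.
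$$
The constant does not depend on $\cP$ or $Q$. Let the measure $Q_\ell^2\nu_{\ell,1}$ tend to the Dirac mass at a chosen point $\theta_\ell$. We get
\begin{equation}
\label{eq:euler}
\Bigl|\sum_\xi w_\xi\prod_{\ell\in\cP}\frac{k_{\ell,\xi(\ell)}(\theta_\ell)}{k_{\ell,1}(\theta_\ell)}\Bigr|\ll1.
\end{equation}
The factor at $\ell$ has logarithm $(\xi(\ell)-1)U_2(\theta_\ell)/\ell+O(\ell^{-2})$, and $U_2$ takes every value in $[-1,3]$.

Let $x=(x_\alpha)$ be any real vector indexed by $\alpha\in(\Z/L_1\Z)^\times$. The sum of $1/\ell$ over each class $\alpha$ diverges. So we can choose $\cP$, consisting of primes as large as we wish, and the $\theta_\ell$, in such a way that $\sum_{\ell\in\cP,\ \ell\equiv\alpha}U_2(\theta_\ell)/\ell=x_\alpha$ for all $\alpha$. In the limit, (\ref{eq:euler}) shows that
$$
x\longmapsto\sum_\xi w_\xi\exp\Bigl(\sum_\alpha(\xi(\alpha)-1)x_\alpha\Bigr)
$$
is a bounded function. The exponentials are distinct characters of a real vector space. Each term is therefore a linear combination of translates of the whole sum, and so is bounded. For $\xi\ne1$ the exponential is unbounded, since some $\xi(\alpha)-1$ has non-zero real part. Thus $w_\xi=0$ for $\xi\ne1$, which proves the claim.

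\medskip
Two integers with the same greatest common divisor with $L_1$ differ by a unit modulo $L_1$. So the claim and (SS2) show that, for $j=dr^2$ prime to $N$, the mass $c_j(4)$ depends only on $d$ and $(r,L_1)$. Regard it as a function of the exponents $v_\ell(j)$, $\ell\nmid N$. For $\ell\nmid L_1$ it vanishes if $v_\ell(j)$ is odd, and it is the same for all even $v_\ell(j)$. For $\ell\mid L_1$ and $n:=2v_\ell(L_1)$ it belongs, as a function of $v=v_\ell(j)$, to the space $E_\ell$ of sequences with $y_{v+2}=y_v$ for $v\ge n$.

The space $E_\ell$ has dimension $n+2$. By (\ref{eq:hecke}), the integral $\int\lambda_{\ell^i}\lambda_{\ell^v}\,d\nu_{\ell,1}$ is $1+\ell+\dots+\ell^{\min(i,v)}$ if $i\equiv v\bmod2$, and $0$ otherwise. For $0\le i\le n+1$ these sequences in $v$ lie in $E_\ell$. They are linearly independent, because $\nu_{\ell,1}$ is a positive measure with infinite support. So they form a basis of $E_\ell$.

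Taking the tensor product over the primes $\ell\mid L_1$ with $\ell\nmid N$, we find a rational Hecke polynomial $P$ such that $c_j(4)=I(P\lambda_j)$ for all $j$ prime to $N$. This is the assertion for such $j$. Multiplying $j$ by a prime $q\mid N$ multiplies the masses of $u-e_\eps P$ by $\eps_q$, so the assertion holds for all $j$.
\end{proof}

\subsection{The cuspidal part}
\label{sec:cuspidal}

\begin{proposition}
\label{prop:cuspidal}
Suppose that $c_j(4)=0$ for all $j$. Then, for $m\ge1$,
$$
\sum_{f\in\cA_0^+,\ m(f)=m}u(f)^2\ll m^{3/4}.
$$
\end{proposition}

\begin{proof}
The form $g_0$ of weight $1/2$ is now constant, so it is zero. By corollary \ref{cor:tensor} we can write $H=\sum_ig^{(i)}\otimes h^{(i)}$ with the least possible number of terms. The span $W\subset\mathsf M_{3/2}$ of the $h^{(i)}$ is determined by $H$, so it is stable under $\Gamma^+$ by proposition \ref{prop:diagonal}. Since $g_0=0$, every element of $W$ vanishes at $\infty$. As $\Gamma^+$ is transitive on the cusps, $W$ consists of cusp forms. Their Fourier coefficients satisfy Hecke's bound $\sum_{b\le X}|h^{(i)}(b)|^2\ll X^{3/2}$, and hence
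$$
\sum_{0<b\le X}|h^{(i)}(b)|^2/b\ll X^{1/2}.
$$

Put $k=2m+2$ and write $F_m=\sum_jA_j\,j^{(k-1)/2}\mathbf e(j\tau)$. Then $A_j=j^{-1/2}\sum_sc_j(s)P_m(s)$. By (\ref{eq:P}) we have $|P_m(s)|\le(1-s/4)^{-1/2}=(j/b)^{1/2}$. Therefore
$$
|A_j|\le\sum_i\ \sum_{a+b=j,\ b>0}|g^{(i)}(a)|\,|h^{(i)}(b)|\,b^{-1/2}.
$$
Young's inequality for convolutions and (SS1) give
\begin{equation}
\label{eq:meansquare}
\sum_{j\le X}A_j^2\ll X^{3/2},
\end{equation}
uniformly in $m$.

Let $\langle\ ,\ \rangle$ be the Petersson product on $\Gamma^+\backslash\fH$. As there is only one cusp, a strip $0\le x\le1$, $y\ge y_0$ with $y_0>0$ covers this quotient. Thus
$$
\langle F_m,F_m\rangle\le(4\pi)^{1-k}\sum_jA_j^2\int_{4\pi jy_0}^\infty e^{-y}y^{k-2}\,dy.
$$
The integral is at most $\Gamma(k-1)$, and also at most $(4\pi jy_0)^{-2}\Gamma(k+1)$. With (\ref{eq:meansquare}) we obtain
$$
\langle F_m,F_m\rangle\ll(4\pi)^{1-k}\,\Gamma(k-1)\,k^{3/2}.
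$$
On the other hand, for a newform $f$ of level $N$ and weight $k$, the Rankin--Selberg formula gives $\langle f,f\rangle\asymp_N(4\pi)^{1-k}\Gamma(k)L(1,\Sym^2f)$. By \cite{HL} and its appendix we have $L(1,\Sym^2f)\gg_Nk^{-1/4}$. The newforms are orthogonal, so $\langle F_m,F_m\rangle=\sum u(f)^2\langle f,f\rangle$, and the proposition follows.
\end{proof}

\noindent
{\bf Proof of theorem \ref{thm:rigidity}.} Let $P$ be as in proposition \ref{prop:identity}, and put $u':=u-e_\eps P$. Then $u'^2=u^2-2Pu+e_\eps P^2$ is geometric. So there is a finite expansion
$$
S_m:=\sum_{f\in\cA_0^+,\ m(f)=m}u'(f)^2=\sum_{s\in[0,4]}c(s)P_m(s),\qquad m\ge0.
$$
By proposition \ref{prop:cuspidal}, applied to $u'$, we have $S_m=o(m)$. Hence $c(4)=0$. By (\ref{eq:P}), $S_m$ is then a finite linear combination of exponentials $e^{im\theta}$ with $\theta\notin2\pi\Z$. In particular it is bounded and has mean value zero. But $S_m\ge0$, so $S_m^2$ also has mean value zero. By Parseval's identity all the coefficients vanish. Thus $S_m=0$ for all $m$, and $u=e_\eps P$. \qed

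\section{Superrigidity}
\label{sec:superrigidity}

\subsection{The main result}
\label{sec:main}

{\bf Proof of theorem \ref{thm:mainintro}.} Let $t$ be arithmetic with denominator $C$. Lift it to $\T^+[1/p]$. It is enough to treat each of the elements $t\prod_q(1+\eps_q\lambda_q)$, which are arithmetic with the same denominator. So we assume that $t=e_\eps t$.

Both $t$ and $t^2$ are arithmetic. By corollary \ref{cor:geometric} and theorem \ref{thm:rigidity}, we have on $\cA_0^+$ a finite expansion
\begin{equation}
\label{eq:expansion}
t=e_\eps\sum_{(i,N)=1}b_i\lambda_i,\qquad b_i\in\Q.
\end{equation}
At this stage the indices $i$ may be divisible by $p$.

\medskip
\noindent
{\it Claim.} If $b_i\ne0$, then $i\mid C$ and $p\nmid i$.

\medskip
It suffices to consider an index $i_0$ which is maximal, for divisibility, among those with $b_i\ne0$. Choose $j\ge1$, prime to $Np$ and to all these indices, such that $X^2-X+i_0j$ is irreducible modulo every $q\mid N$. This is possible by the Chinese remainder theorem, since the map $x\mapsto x-x^2$ on $\mathbb F_q$ misses a non-zero value. We compute the mass $c_j(s_0)$ of $t$ at $s_0:=1/(i_0j)$.

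By (\ref{eq:expansion}), $t\lambda_j$ is a linear combination of the $\lambda_{eij}$ with $e\mid N$ and $b_i\ne0$. In the trace formula (\ref{eq:TF}) for $\phi_{eij}$, the elements $\gamma$ which contribute are those represented by an element of reduced norm $eij$ in one of the maximal orders attached to $x_1,\dots,x_h$. All of them have positive coefficients. For such an element $s(\gamma)=r^2/(eij)$ with $r\in\Z$. The equality $s(\gamma)=s_0$ means that $ei=i_0r^2$. This forces $e=1$, because $e$ is squarefree and prime to $ii_0$. It then forces $i=i_0$, by maximality.

For $e=1$ and $i=i_0$ there is a contribution. Indeed, a root of $X^2-X+i_0j$ generates an imaginary quadratic field in which every $q\mid N$ is inert. So it lies in $D$, and hence in a maximal order, which is conjugate to one of the above.

Therefore $c_j(s_0)\ne0$. By corollary \ref{cor:geometric} we get $C/i_0\in\Z$ and $1/i_0\in\Z_p$. This proves the claim.

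\medskip
The right hand side of (\ref{eq:expansion}) now defines an element of $T^+\otimes\Q$ of the required form. It agrees with $t$ on $\cA_0^+$, so it equals $t$ by lemma \ref{lemma:density}. Conversely, every element of $T\otimes\Q$ is arithmetic, by the integrality of the $a_j(f)$ and the bound (\ref{eq:hecke}). \qed

\begin{remark}
The hypotheses cannot simply be dropped. By \S\ref{sec:identity}, the $\lambda_\ell$ with $\ell\nmid Np$ are algebraically independent on each $\cA_\eps$. So the element $(1+p\lambda_\ell^2)^{-1}\in\T$, which satisfies i) and iii), is not in $T\otimes\Q$. Neither is an idempotent of $\T$ which is non-constant on some $\cA_\eps$, although it satisfies ii) and iii). The characteristic function of a single Galois orbit satisfies all three conditions, so $p$-adic analyticity is needed as well.
\end{remark}

\subsection{On families of global Galois representations}
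\label{sec:galois}

{\bf Proof of theorem \ref{thm:galoisintro}.} Fix $\eps$, and enlarge $\Sigma$ so that it contains the primes dividing $Np$. We have $\lambda_{\ell^i}(f)=\tr\Sym^i\rho_f(\Frob_\ell)$. So theorem \ref{thm:mainintro} gives, for each $\ell\notin\Sigma$, rational numbers $b_i(\ell)$ such that
\begin{equation}
\label{eq:local}
\tr R_f(\Frob_\ell)=\sum_{i=0}^ab_i(\ell)\tr\Sym^i\rho_f(\Frob_\ell)\qquad\mbox{for all }f\in\cA_\eps.
\end{equation}
We have to show that the $b_i$ are characters of representations of $G_\Q$.

By (\ref{eq:plancherel}), $\cA_\eps$ contains forms of level $N$ in every large even weight. Such a form $g$ does not have complex multiplication, so $\rho_g$ has Zariski dense image in $\GL_2$ \cite{ribet}. If $g$ has weight $k$, then ${\rm ad}^0\rho_g$ has Hodge--Tate weights $0$ and $\pm(k-1)$. So forms of different weights have non-isomorphic adjoint representations.

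Choose forms $f_0,\dots,f_a\in\cA_\eps$ of level $N$ and of distinct weights. Let $\cG_0$ be the Zariski closure of the image of $G_\Q$ in $\bigoplus_\nu(\rho_{f_\nu}\oplus R_{f_\nu})$. Choose one more such form $f_\ast$, of yet another weight, such that ${\rm ad}^0\rho_{f_\ast}$ does not occur in the Lie algebra of $\cG_0$. Let $\cG$ be the Zariski closure obtained by adding $\rho_{f_\ast}\oplus R_{f_\ast}$ to the sum. It is a reductive group, possibly disconnected.

For $g\in\{f_0,\dots,f_a,f_\ast\}$, exactly one simple factor $S_g$ of the derived group of $\cG^\circ$ acts non-trivially in $\rho_g$. It is normal in $\cG$, and $\rho_g$ maps it isomorphically onto $\SL_2$. Its Lie algebra is ${\rm ad}^0\rho_g$ as a representation of $G_\Q$. Hence the $S_g$ are distinct, and $S:=S_{f_\ast}$ has trivial image in $\cG_0$.

For $x\in\cG$ consider the linear system
$$
\tr R_{f_\nu}(x)=\sum_{i=0}^a\beta_i(x)\tr\Sym^i\rho_{f_\nu}(x),\qquad0\le\nu\le a.
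$$
All the $\rho_{f_\nu}$ have the same determinant. So the determinant of the system is the Vandermonde determinant of the numbers $\tr\rho_{f_\nu}(x)$. Translation by $S_{f_\nu}$ varies the $\nu$-th of these numbers and fixes the others. The determinant is therefore non-zero on a dense open subset $U\subset\cG$, and on $U$ the system defines regular functions $\beta_i$. Both $U$ and the $\beta_i$ are invariant under conjugation and under translation by $S$.

The preimage of $U$ in $G_\Q$ is open. It is also dense, because the image of a non-empty open subset of $G_\Q$ is Zariski dense in some connected component of $\cG$. By Chebotarev's theorem, the Frobenius elements which map to $U$ are dense in $G_\Q$. For these we have $\beta_i(\Frob_\ell)=b_i(\ell)$. So (\ref{eq:local}) gives
$$
\tr R_{f_\ast}=\sum_{i=0}^a\beta_i\tr\Sym^i\rho_{f_\ast}\qquad\mbox{on }U.
$$
On the other hand, decomposing $R_{f_\ast}$ under the normal subgroup $S\cong\SL_2$ gives
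$$
R_{f_\ast}\cong\bigoplus_{i\ge0}W_i\otimes\Sym^i\rho_{f_\ast},\qquad W_i:={\rm Hom}_S\bigl(\Sym^i\rho_{f_\ast},R_{f_\ast}\bigr),
$$
where the $W_i$ are representations of $\cG/S$. On a coset $xS\subset U$ the functions $\beta_i$ and $\tr W_i$ are constant, while the functions $\tr\Sym^i\rho_{f_\ast}$ are linearly independent. Hence $\beta_i=\tr W_i$ on $U$ for $i\le a$, and $W_i=0$ for $i>a$.

Finally let $f\in\cA_\eps$ be arbitrary. By (\ref{eq:local}), the representations $R_f$ and $\bigoplus_iW_i\otimes\Sym^i\rho_f$ have the same trace on a dense set of Frobenius elements. Both are continuous and semisimple, so they are isomorphic. \qed

\end{document}
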